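\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fe}[1]{[\![#1]\!]}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
\newcommand{\pf}{\noindent{\it Proof.} }

\title{Super-Liouville Quantum Gravity on the Riemann sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
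We construct the $N=1$ supersymmetric Liouville field theory on the Riemann sphere, introduced by Polyakov in 1981 to describe the fermionic string, for all sufficiently small values of the coupling constant. Once the fermions are integrated out, the path integral is a positive measure. We obtain it as a limit in total variation, with no renormalization other than normal ordering of the superpotential. We show that the Neveu--Schwarz correlation functions exist under the Seiberg bounds, and we prove their conformal covariance, their KPZ scaling law and, for weights up to $3Q/4$, a Ward identity of global supersymmetry.
\end{abstract}

\noindent{\bf Key words or phrases:} super-Liouville theory, supersymmetry, Gaussian multiplicative chaos, renormalized determinants, Seiberg bounds.

\noindent{\bf MSC subject classifications:} 81T40, 81T60, 81T08, 60D05.

\section{Introduction}

Polyakov's 1981 work on noncritical strings consists of two consecutive papers. The first \cite{Pol1} reduces the bosonic string to Liouville theory. The second \cite{Pol2} reduces the fermionic string to the supersymmetric extension of that theory.

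The first path integral was turned into a measure by David, Kupiainen, Rhodes and Vargas \cite{DKRV}, and the programme that they started is now largely carried out. The DOZZ formula \cite{KRV2}, the conformal bootstrap \cite{GKRV1,GKRV2} and the theory of conformal blocks \cite{BGKRX} are established, and the link with conformally embedded planar maps is known for several models \cite{HY,OAI}. The construction has been extended to other bosonic theories, such as the Toda theories \cite{CRV}; see \cite{RV2} for a survey. As far as we know, the second path integral has not been constructed for any value of its coupling. We construct it here for small coupling.

{\it Classical} super-Liouville theory couples a real field $\phi$ to a Majorana fermion $(\psi,\bar\psi)$ through the action
\begin{equation}\label{action}
\frac1{4\pi}\int\big(|\nabla\phi|^2+QR\phi\big)+\frac1{2\pi}\int\big(\psi\bar\partial\psi+\bar\psi\partial\bar\psi\big)+i\mu\int\psi\bar\psi\,e^{\beta\phi}+\frac{\pi\mu^2}{\beta^2}\int e^{2\beta\phi},
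\end{equation}
where $R$ is the curvature of the background metric and $\mu,\beta>0$. The parameter $b$ of the physics literature is $\beta/\sqrt2$. Supersymmetry fixes the coefficient of the last term.

In the {\it quantum} theory one takes
$$Q=\frac1\beta+\frac\beta2,$$
and one expects a superconformal field theory of central charge $\frac32+6Q^2$ \cite{DHK}. Its basic observables are the Neveu--Schwarz vertex operators $V_\alpha=e^{\alpha\phi}$, of conformal weight $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. Physicists have proposed formulas for their three point function \cite{RS,Pog} and have tested the bootstrap numerically \cite{BBNZ}.

The method of \cite{DKRV} does not apply, because it rests on the fact that the bosonic interaction contributes a weight between $0$ and $1$. Here the fermions produce a determinant which is larger than $1$, with the Gaussian multiplicative chaos $M=\mu e^{\beta\phi}$ in the role of a mass. At cutoff $\epsilon$, the logarithm of this determinant and the last term of \eqref{action} both diverge like $\epsilon^{-\beta^2}$. Their difference converges but has no sign, and one has to show that its exponential is integrable. The chaos has only finitely many moments, and the bound must be uniform in the constant mode of $\phi$. The closest precedents are Seiler's treatment of the Yukawa model by renormalized determinants \cite{Sei}, whose starting point we adopt, and the Wess--Zumino model on a cylinder \cite{JLW}. Both are massive models with polynomial interactions.

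We show that there is an absolute constant $\beta_0>0$ such that the following holds for $\beta<\beta_0$ and weights $|\alpha_j|<Q$. The regularized path integral with insertions $V_{\alpha_j}(z_j)$ converges to a finite nonzero limit if and only if $\sum_j\alpha_j>2Q$, and the limit obeys the KPZ scaling law (Theorem \ref{th:seiberg}). It is covariant under M\"obius maps (Theorem \ref{th:mobius}). For $|\alpha_j|\le 3Q/4$, a range which allows any number $n\ge3$ of insertions, it satisfies a Ward identity of supersymmetry (Theorem \ref{th:susy}). The constant $\beta_0$ is not explicit, and we do not compute the structure constants.

The main step is the stability bound of Section \ref{sec:stab}. A deterministic inequality first dominates the weight by the exponential of a sum of bounded local terms, one for each position and scale. We then switch these terms on from coarse to fine scales and control the growth of the partition function. Interpolation in the scale goes back to Polchinski (see \cite{BBD}), and integration by parts against the chaos is used in \cite{KRV1}. Here the two are combined with an inequality of Cram\'er--Rao type, which shows that the bosonic potential compensates the fermions at each scale under the interacting measure.

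\section{Background}

Throughout, $\beta$ is smaller than an absolute constant. Unless we say otherwise, $\lesssim$, $\asymp$ and $O(\cdot)$ hide absolute constants. We write $C_*$ for constants that may depend on $\beta$ and on the insertions, but not on the cutoff, the constant mode or $\mu$.

\subsection{Smoothing kernels}

We identify $\R^2$ with $\C$ and set $|x|_*=(1+|x|^2)^{1/2}$, $G(x)=-\ln|x|$ and $S(x)=1/x=-2\partial G(x)$. For $t\in\R$ let
$$P_t(x)=\frac{e^{2t}}{2\pi}e^{-e^{2t}|x|^2/2},\qquad D_t=P_t*P_t,\qquad a_t(x)=1-e^{-e^{2t}|x|^2/4}.$$
Then $\partial_ta_t=2\pi|x|^2D_t$ and $1-a_t=4\pi e^{-2t}D_t$. Let $\Pi_t^0$ be the probability density proportional to $|e^tx|_*^{-6}$, and let $\Pi_t=\Pi^0_t*P_t\asymp\Pi^0_t$.

Given a measure $M$, we describe it at position $x$ and scale $e^{-t}$ by
$$u=u_t(x)=e^{-t}P_t*M(x),\qquad m=m_t(x)=e^{-t}\Pi_t*M(x)=\Pi_t^0*u_t(x),$$
and we put $dV=e^{2t}dt\,dx$. On functions at scale $t$, the symbols $\nabla$ and $\Delta$ stand for $e^{-t}\nabla_x$ and $e^{-2t}\Delta_x$. There is an absolute constant $C_0\ge1$ such that
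\begin{equation}\label{basic}
\begin{gathered}
\partial_tu=-u-\Delta u,\qquad u+|\nabla u|\le C_0m,\\
m_t(y)\lesssim|e^t(x-y)|_*^6\,m_t(x),\qquad e^tM(B(x,e^{-t}))\lesssim m_t(x).
\end{gathered}
\end{equation}

\subsection{The free field and its chaos}\label{sec:gff}

Fix a smooth radial probability density $\varrho$ supported in the unit disc and let $\theta_\varrho=\int(G*\varrho)\varrho$. Let $X$ be the Gaussian Free Field with $\int X\varrho=0$. Its covariance is $G(x-y)-G*\varrho(x)-G*\varrho(y)+\theta_\varrho$, and $\mathbb P$ denotes its law. Given distinct points $z_1,\dots,z_n\in\C$ and weights $\alpha_j<Q$, set
$$s=\sum_j\alpha_j-2Q,\qquad h=\sum_j\alpha_jG(\cdot-z_j)-s\,G*\varrho,\qquad \phi=c+X+h .$$
We let $\LF_{\bf z}$ be the law of $\phi$ under the infinite measure
$$e^{-s^2\theta_\varrho/2}\prod_{j<k}|z_j-z_k|^{-\alpha_j\alpha_k}\;e^{sc}dc\otimes\mathbb P .$$
This is the free part of the measure of \cite{DKRV}, for the $\gamma\in(0,2)$ such that $Q=\frac2\gamma+\frac\gamma2$. It does not depend on $\varrho$. Let $\zeta$ be a M\"obius map with all $\zeta(z_j)$ finite, and put $\phi^\zeta=\phi\circ\zeta+Q\ln|\zeta'|$. By \cite[Section 3.2]{DKRV}, see also \cite{AHS},
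\begin{equation}\label{LFcov}
\text{the image of $\LF_{\zeta({\bf z})}$ under $\phi\mapsto\phi^\zeta$ is }\prod_j|\zeta'(z_j)|^{-2\Delta_{\alpha_j}}\,\LF_{\bf z}.
\end{equation}

From now on $M$ is the Gaussian multiplicative chaos \cite{Kah,RV1}
$$M(dx)=\mu\lim_{t\to\infty}e^{-\beta^2t/2}e^{\beta P_t*\phi(x)}\,dx .$$
The mass of a ball has all negative moments. Since $\beta Q=1+\beta^2/2$, the chaos of $\phi^\zeta$ is
\begin{equation}\label{Mcov}
M^\zeta(dy)=|\zeta'(y)|^{-1}M(d\zeta(y)).
\end{equation}

We use Gaussian integration by parts in the following form. Write $\nabla M=\beta M\nabla\phi$. Inside an expectation, the factor $\nabla X(y)$ is replaced by the derivative of the other factors in the direction
\begin{equation}\label{direction}
\nabla G(y-\cdot)-\nabla G*\varrho(y).
\end{equation}
The second term is constant, so it acts as a derivative in $c$. The first term, acting on a functional $H$ of $M$, produces an integral of $\nabla G(y-y')\frac{\delta H}{\delta M}(y')$ against $M(dy)M(dy')$. It does not act on $M(dy)$ itself, because the mollified $\nabla G$ vanishes at $0$.

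To justify this, mollify the factor $M$ which is being differentiated and pass to the limit. The kernel $|y-y'|^{-1}$ is locally integrable against $M\otimes M$, and a small neighbourhood of the diagonal contributes little in $L^p$, uniformly in the mollification. This holds away from the $z_j$, and it holds everywhere if $|\alpha_j|\le3Q/4$, by \eqref{momB} below.

\subsection{Fermions}

The free fermions have the contractions $\psi(y)\psi(y')\to S(y-y')$ and $\bar\psi(y)\bar\psi(y')\to\bar S(y-y')$. In the interaction we replace $S$ by
$$S_T=\sqrt{a_T}\,S,\qquad S_T(0)=0,$$
and we denote by $K_T$ the operator with kernel $S_T(y-y')$ on $L^2(M)$. It is Hilbert--Schmidt by Lemma \ref{lem:A1}. Wick's rule shows that the free expectation of $\exp(-i\int\psi\bar\psi\,dM)$ is
$$\sum_{k\text{ even}}\frac1{k!}\int\big|\mathrm{Pf}\big(S_T(y_i-y_j)\big)\big|^2\prod_{i=1}^kM(dy_i)=\det(1+K_T^*K_T)^{1/2}.$$

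Let $\fe{\cdot}$ be the normalized fermionic expectation in the presence of this interaction. It obeys Wick's rule and the equations
\begin{equation}\label{SD}
\begin{aligned}
\fe{\psi(y)\cX}&=\fe{\text{contractions of $\psi(y)$ with }\cX}-i\int S_T(y-y')\fe{\bar\psi(y')\cX}M(dy'),\\
\fe{\bar\psi(y)\cX}&=\fe{\text{contractions of $\bar\psi(y)$ with }\cX}+i\int\bar S_T(y-y')\fe{\psi(y')\cX}M(dy').
\end{aligned}
\end{equation}
Two point functions are therefore obtained by applying $(1-\mathbf K_T)^{-1}$ to the free ones, where
$$\mathbf K_T=-i\begin{pmatrix}0&K_T\\K_T^*&0\end{pmatrix}.$$
This operator is anti-self-adjoint, so $\|(1-\mathbf K_T)^{-1}\|\le1$. The external fields $\psi(z_j)$ and $\psi(f)=\int f\psi$ are not regularized: their contractions are given by $S$.

\section{Super-Liouville theory on the sphere}

The regularized weight associated with \eqref{action} is $e^{F_T}$, where
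\begin{equation}\label{FT}
F_T=\frac12\ln\det(1+K_T^*K_T)-\frac\pi{\beta^2}\int(P_T*M)^2dx .
\end{equation}
For an observable $\cX$ we set
$$\Big\langle\cX\prod_jV_{\alpha_j}(z_j)\Big\rangle_{\mu,T}=\int\fe{\cX}\,e^{F_T}\,d\LF_{\bf z},$$
and we drop the index $T$ in the limit $T\to\infty$.

\subsection{The renormalized weight}

Let $\ell(x)=x-\ln(1+x)$. Then $F_T=\cR_T[M]-\frac12\Tr\ell(K_T^*K_T)$, where the quadratic part is
$$\cR_T[M]=\frac12\|K_T\|_2^2-\frac\pi{\beta^2}\int(P_T*M)^2dx=\int_{-\infty}^TN_t[M]\,dt .$$
Its density in scale is
\begin{equation}\label{Nt}
N_t[M]=\iint k_t(y-y')M(dy)M(dy')=\pi e^{2t}\int\eta\,dx,
\end{equation}
with
$$k_t=\pi\big(D_t-\beta^{-2}\partial_tD_t\big),\qquad \eta=u^2-2\beta^{-2}|\nabla u|^2 .$$
The integral $\int D_t(y)|y|^{-\beta^2}dy$ is proportional to $e^{\beta^2t}$, so
\begin{equation}\label{mean0}
\int k_t(y)|y|^{-\beta^2}dy=0 .
\end{equation}
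As $|y-y'|^{-\beta^2}$ is the singularity of the two point function of $M$, this identity expresses the cancellation between bosons and fermions.

\begin{proposition}{\bf (Convergence of the weight)}\label{prop:conv}
Let $\alpha_j<Q$ for all $j$, and fix $c$. Then $K_T$ converges in probability, in the Schatten norm $\|\cdot\|_4$, to an operator $K$ with kernel $S(y-y')$. Moreover $\cR_T$ converges to $\cR=\int_\R N_tdt$, and $F_T$ converges to
$$F=\cR-\tfrac12\Tr\ell(K^*K).$$
\end{proposition}

\pf A kernel bounded by $e^t|e^t(y-y')|_*^{-6}$ defines an operator $L$ on $L^2(M)$ with $\|L\|_4^4\lesssim e^{2t}\int m_t^4dx$. To see this, cut the plane into squares of side $e^{-t}$ and apply the arithmetic-geometric mean inequality to the four masses in $\Tr(L^*L)^2$. Now
$$S_T=(\sqrt{a_T}-a_T)S+\int_{-\infty}^T(\partial_ta_t)S\,dt,$$
and each term is such a kernel, up to a constant factor. Lemma \ref{lem:A1} then gives the convergence of $K_T$, and also that of $\cR_T$.

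The function $x\mapsto\ell(x^2)$ has derivative $O(x^3)$. Singular values satisfy Mirsky's inequality $\sum_i|s_i(L)-s_i(L')|^p\le\|L-L'\|_p^p$, see \cite{Sim}. Hence $\Tr\ell(L^*L)$ is continuous for $\|\cdot\|_4$.\qed

\begin{remark}
Since $M$ is singular, $\int(P_T*M)^2dx\to\infty$. So $\pi/\beta^2$, the value dictated by supersymmetry in \eqref{action}, is the only coefficient for which \eqref{FT} converges.
\end{remark}

\subsection{Seiberg bounds and KPZ scaling law}

\begin{theorem}{\bf (Existence of the correlation functions)}\label{th:seiberg}
There is an absolute constant $\beta_0>0$ such that the following holds for $\beta<\beta_0$, $\mu>0$, distinct points $z_j\in\C$ and weights $|\alpha_j|<Q$. If $\sum_j\alpha_j>2Q$, then $e^{F_T}\to e^F$ in $L^1(\LF_{\bf z})$, and
$$0<\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_\mu=\mu^{-s/\beta}\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_1<\infty .$$
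If $\sum_j\alpha_j\le2Q$, the correlation function is infinite.
\end{theorem}

The theorem rests on the next proposition, whose proof occupies Section \ref{sec:stab}. We write $B$ for the unit disc.

\begin{proposition}{\bf (Stability)}\label{prop:stab}
There is $\epsilon_0>0$ such that, for $\beta<\beta_0$, $|\alpha_j|<Q$, $T\ge1$ and $c_0\in\R$,
$$\int_{c_0}^{c_0+1}\E\big[e^{2F_T+\epsilon_0M(B)}\big]\,dc\le C_* .$$
\end{proposition}

\noindent{\it Proof of Theorem \ref{th:seiberg}.} The mass $M(B)$ is $\mu e^{\beta c}$ times a variable which has all negative moments and does not depend on $c$. By H\"older's inequality, for every $N\ge0$ and every function $Y$ of $(c,X)$,
\begin{equation}\label{holder}
\int_{c_0}^{c_0+1}\E\big[e^{F_T}|Y|\big]dc\le C\,e^{-N\max(c_0,0)}\Big(\int_{c_0}^{c_0+1}\E[|Y|^4]dc\Big)^{1/4},
\end{equation}
where $C$ depends neither on $T$ nor on $c_0$. If $s>0$, the tails of the $c$ integral are therefore small uniformly in $T$. On bounded intervals of $c$, the functions $e^{F_T}$ are bounded in $L^2$ and converge in measure. So they converge in $L^1(\LF_{\bf z})$. The limit is positive because $F$ is finite.

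The scaling law holds because $F$ depends on $\mu$ and $c$ only through $\mu e^{\beta c}$. Finally $F\to0$ as $c\to-\infty$, so Fatou's lemma gives the divergence when $s\le0$.\qed

\subsection{Conformal covariance}

Under the assumptions of Theorem \ref{th:seiberg} with $s>0$, let $\mathbb P_{\bf z}$ be the probability measure proportional to $e^Fd\LF_{\bf z}$.

\begin{theorem}{\bf (Conformal covariance)}\label{th:mobius}
Let $\zeta$ be a M\"obius map with all $\zeta(z_j)$ finite. Then
$$\Big\langle\prod_jV_{\alpha_j}(\zeta(z_j))\Big\rangle_\mu=\prod_j|\zeta'(z_j)|^{-2\Delta_{\alpha_j}}\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_\mu ,$$
and the law of $\phi\circ\zeta+Q\ln|\zeta'|$ under $\mathbb P_{\zeta({\bf z})}$ is $\mathbb P_{\bf z}$.
\end{theorem}

\pf By \eqref{LFcov} it suffices to show that $F(\phi^\zeta)=F(\phi)$ almost everywhere. We have
\begin{equation}\label{cross}
\zeta(y)-\zeta(y')=(y-y')\sqrt{\zeta'(y)}\sqrt{\zeta'(y')}.
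\end{equation}
The operator $K$ is determined by its matrix elements between bounded functions with compact support away from the insertions, and these are absolutely convergent integrals of $S$. By \eqref{Mcov} and \eqref{cross}, the operators $K$ of $\phi$ and $\phi^\zeta$ differ by unitary maps on either side. So they have the same singular values.

We turn to $\cR$. Fix $c$, and let $f$ be smooth with compact support avoiding the insertions and $\zeta(\infty)$. By Lemma \ref{lem:A2}, $\cR_T[fM]$ converges in $L^2(\mathbb P)$. Let $Y=\exp\int Xv$ for a test function $v$ of integral zero. Then
$$\E\big[Y\,fM(dy)\,fM(dy')\big]=A(y,y')|y-y'|^{-\beta^2}dy\,dy',$$
where $A$ is smooth with compact support. By \eqref{mean0} we may subtract $A(y,y)$ before letting $T\to\infty$. We obtain
$$\E\big[Y\cR[fM]\big]=\frac12\iint\frac{A(y,y')-A(y,y)}{|y-y'|^{2+\beta^2}}\,dy\,dy' .$$
This is the value at $\epsilon=0$ of the meromorphic continuation in $\epsilon$ of
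$$\frac12\iint A(y,y')|y-y'|^{\epsilon-2-\beta^2}dy\,dy',$$
which has no pole there. By \eqref{Mcov} and \eqref{cross}, the same computation for $\cR[(f\circ\zeta)M^\zeta]$ leads to the same integral, multiplied inside by the power $\epsilon$ of a smooth positive function. This does not change the value at $\epsilon=0$. The variables $Y$ are total in $L^2$, so $\cR[fM]=\cR[(f\circ\zeta)M^\zeta]$.

Now let $f$ increase to $1$ through cutoff functions which are admissible in the sense of Lemma \ref{lem:A1}, in both coordinates. That lemma and dominated convergence at each fixed $t$ give $\cR[M]=\cR[M^\zeta]$.\qed

\subsection{Supersymmetry}

The holomorphic supercharge acts by $\delta\phi=\psi$ and $\delta\psi=-2\partial\phi$. It sends $V_\alpha$ to $\alpha\psi V_\alpha$. Our cutoff breaks this symmetry, but the limit restores it.

\begin{theorem}{\bf (Supersymmetry Ward identity)}\label{th:susy}
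Let $\beta<\beta_0$, $|\alpha_j|\le3Q/4$ and $\sum_j\alpha_j>2Q$. For every $f\in C_c^\infty(\C)$, the correlation functions below exist as limits $T\to\infty$, and
$$-2\Big\langle\partial\phi(f)\prod_jV_{\alpha_j}(z_j)\Big\rangle_\mu=\sum_k\alpha_k\Big\langle\psi(f)\psi(z_k)\prod_jV_{\alpha_j}(z_j)\Big\rangle_\mu .$$
\end{theorem}

\pf We omit the vertex operators from the notation, and in this proof constants may depend on all the data but $T$ and $c$. Set
$$s_f(y)=\int f(x)S(x-y)dx,\qquad \Sigma(y)=\fe{\psi(y)\psi(f)},\qquad\Gamma(y)=\fe{\bar\psi(y)\psi(f)} .$$

{\it Step 1: bounds on the propagators.} Let
$$A=1+\sup_{y\in\C,\ \rho\le1}|y|_*^{8/5}\rho^{-6/5}M(B(y,\rho)).$$
By Lemma \ref{lem:A3}, $A$ has as many moments as we shall need. For $\frac15<a\le1$ and $|y-y'|\le1$,
$$\int|y-y''|^{-1}|y''-y'|^{-a}M(dy'')\lesssim A\,|y-y'|^{\frac15-a}.$$
Near the diagonal, the kernel of $\mathbf K_T^i$ is therefore $O\big(A^{i-1}(|y-y'|+e^{-T})^{-1+(i-1)/5}\big)$ for $i\le4$, and the exponent obtained for $i=4$ remains valid for larger $i$. Far from the diagonal it is $O(A^{i-1}|y-y'|^{-1})$. In particular the rows of $\mathbf K_T^4$ belong to $L^2(M)$. We write
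$$(1-\mathbf K_T)^{-1}=\sum_{i<8}\mathbf K_T^i+\mathbf K_T^4(1-\mathbf K_T)^{-1}\mathbf K_T^4 .$$
It follows that, for some integer $q$:
\begin{itemize}
\item each two point function of $\psi(y),\bar\psi(y),\psi(y'),\bar\psi(y')$ differs from its free value by $O(A^qe^{4T/5})$, and $D_T*M=O(Ae^{4T/5})$;
\item $\Sigma$ and $\Gamma$ are $O(A^q)$, and by \eqref{SD} so are their H\"older norms of exponent $1/5$.
\end{itemize}
By \eqref{SD},
\begin{equation}\label{I2}
\fe{\psi(f)\psi(z_k)}=s_f(z_k)-i\int S(y-z_k)\Gamma(y)M(dy).
\end{equation}
Since $K_T\to K$, the function $\Gamma$ converges in $L^2(M)$. It is also uniformly bounded, and $\int|y-z_k|^{-1}M(dy)\lesssim A$. So \eqref{I2} converges in probability and is $O(A^{q+1})$. By \eqref{holder}, both sides of the theorem converge.

{\it Step 2: an identity at finite $T$.} The derivative of $e^{F_T}\fe{\cX}$ with respect to $M$ at $y$ is $e^{F_T}\fe{\cX\cO(y)}$, where
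$$\cO(y)=-i\psi\bar\psi(y)-2\pi\beta^{-2}D_T*M(y).$$
Under $\LF_{\bf z}$, the constant term of \eqref{direction} cancels the term $-sG*\varrho$ of $h$, after integration by parts in $c$. Hence
\begin{equation}\label{I1}
-2\langle\partial\phi(f)\rangle_T=\sum_k\alpha_ks_f(z_k)\langle1\rangle_T+\beta\Big\langle\int s_f\,\cO\,dM\Big\rangle_T .
\end{equation}
By \eqref{SD}, $\partial\Gamma=i\pi D'*(\Sigma M)$, where $\pi D'=\partial\bar S_T$. Integrating by parts in the identity $\int\partial(\Gamma M)=0$, we get
\begin{multline}\label{loop}
0=\beta\sum_k\alpha_k\Big\langle\int S(\cdot-z_k)\Gamma\,dM\Big\rangle_T-2\pi i\Big\langle\iint D'(y-y')\Sigma(y')\Big\rangle_T\\
+\beta^2\Big\langle\iint S(y-y')\,\bar\psi(y)\psi(f)\cO(y')\Big\rangle_T .
\end{multline}
Here and below, double integrals are taken against $M(dy)M(dy')$. To obtain \eqref{I1} and \eqref{loop}, one first replaces $e^{F_T}$ by $e^{F_T}/(1+e^{F_T}/L)$ and inserts cutoffs in $c$ and $y$. These are removed by dominated convergence, using Step 1 and \eqref{holder}.

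We now compute $\fe{\psi(y')\cO(y')\psi(f)}$ in two ways: once from $\psi(y')^2=0$, and once from \eqref{SD}. This gives
$$i\int S_T(y-y')\fe{\bar\psi(y)\psi(f)\cO(y')}M(dy)=s_f(y')\fe{\cO(y')}-2\pi\beta^{-2}D_T*M(y')\,\Sigma(y').$$
Substitute this in \eqref{loop} and compare with \eqref{I2} and \eqref{I1}. The result is
$$\sum_k\alpha_k\langle\psi(f)\psi(z_k)\rangle_T+2\langle\partial\phi(f)\rangle_T=\frac i\beta\langle\mathrm{Err}\rangle_T,$$
where
$$\mathrm{Err}=\iint\Big(\beta^2(S-S_T)(y-y')\fe{\bar\psi(y)\psi(f)\cO(y')}+2\pi i(D_T-D')(y-y')\Sigma(y')\Big).$$

{\it Step 3: the error vanishes.} By Wick's rule and Step 1,
$$\fe{\bar\psi(y)\psi(f)\cO(y')}=i\bar S_T(y-y')\Sigma(y')+O(A^{2q}e^{4T/5}).$$
By Lemma \ref{lem:A3}, $\iint|S-S_T|$ has $L^8$ norm $O(e^{-T+C\beta^2T})$, so the remainder is negligible. What is left is $i\iint\kappa_T(y-y')\Sigma(y')$. With $b=\sqrt{a_T}$, viewed as a function of $r=|y|$, the kernel is
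$$\kappa_T=\beta^2\frac{b-b^2}{r^2}-\frac{(b-b^2)'}r=-r^{\beta^2-1}\big(r^{-\beta^2}(b-b^2)\big)'.$$
Thus $\int\kappa_T(y)|y|^{-\beta^2}dy=0$.

Take a smooth partition of unity $(f_i)$ at scale $e^{-T/2}$, and freeze $\Sigma$ on the support of each $f_i$. This bounds the last integral by a constant times
$$A^q\Big(e^{-T/10}\iint|\kappa_T(y-y')|+\sum_i\Big|\iint f_i(y')\kappa_T(y-y')\Big|\Big).$$
By Lemma \ref{lem:A3}, the bracket tends to $0$ in $L^8$. So $\mathrm{Err}\to0$ in $L^4$, with a bound polynomial in $e^{\beta c}$, and \eqref{holder} concludes.\qed

\section{Stability}\label{sec:stab}

We prove Proposition \ref{prop:stab}. After a translation we may assume that $z_1=0$. We fix a small absolute constant $\delta>0$, and then take $\beta$ small depending on $\delta$. Implicit constants do not depend on $\delta$. Integrals against $dV$ are over $t\le T$ unless indicated otherwise. Define
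$$\tau(u)=\frac{\delta u}{\delta+u},\qquad\sigma(u)=\frac{\delta u^3}{(\delta+u)^2},\qquad\Psi(u)=\tau(u)^2+\sigma(u)=\frac{\delta u^2}{\delta+u}.$$
The functions $\Psi$, $\sigma$ and $u^2-\Psi$ are convex, and for all $\nu\ge0$
\begin{equation}\label{Psi}
2\Psi-u\Psi'=\sigma,\qquad\Psi''=2(1+u/\delta)^{-3},\qquad\tau^3/\delta\le\sigma,\qquad\nu\tau^2\le\tau^3/\delta+\delta^2\nu^3 .
\end{equation}

The insertions and the point at infinity require a weight. Let $\omega_j(t,x)=|e^t(x-z_j)|_*^{-1}$. Let $\chi_0$ be a smooth nondecreasing function which vanishes for $t\le T_0-1$ and equals $1$ for $t\ge T_0$. We set
$$\omega=\omega_1+\chi_0(t)\sum_{j\ge2}\omega_j,$$
and take $T_0$ so large that $\omega\le2$. Finally let
$$\Theta(m)=(1-3C_0m/\delta)_+^2,\qquad W=(1-\omega/4)\,\Theta(m),\qquad\fd=\tau(m)^3/\delta+\omega\,\tau(m)^2 .$$
Both $W\eta$ and $\fd$ are bounded. Proposition \ref{prop:stab} follows from the next two lemmas.

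\begin{lemma}\label{lem:det}
There is an absolute constant $c_1>0$ such that, almost surely,
$$F_T\le C_*+\int\Big(\pi W\eta-c_1\beta^{-2}\big(\fd+\sigma(m)\big)\Big)dV .$$
\end{lemma}

Let $\E_{c_0}$ denote expectation when $c$ is independent of $X$ and has a density proportional to $\exp(-10\beta|c-c_0|_*)$.

\begin{lemma}\label{lem:main}
For all $T$ and $c_0$,
$$\E_{c_0}\Big[\exp\int\big(2\pi W\eta-c_1\beta^{-2}\fd\big)dV\Big]\le C_* .$$
\end{lemma}

Indeed, the two lemmas bound the expectation of $\exp(2F_T+\int\sigma(m)dV)$. The density of $c$ is bounded below on $[c_0,c_0+1]$. Moreover $\sigma(m)\ge\delta(m-2\delta)$, and $m_t(x)\gtrsim M(B)$ for $t\in[0,1]$ and $x\in B$.

\subsection{Proof of Lemma \ref{lem:det}}

{\it Step 1: the potential.} By \eqref{basic} and \eqref{Psi},
$$\frac d{dt}\,e^{2t}\!\int\Psi(u)dx=e^{2t}\!\int\big(\sigma(u)+\Psi''(u)|\nabla u|^2\big)dx .$$
The quantity $e^{2t}\int u^2dx$ tends to $0$ as $t\to-\infty$, by Lemma \ref{lem:A1}. Therefore
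\begin{equation}\label{pot}
\int(P_T*M)^2dx=\int\big(\sigma(u)+\Psi''(u)|\nabla u|^2\big)dV+e^{2T}\!\int\big(u_T^2-\Psi(u_T)\big)dx .
\end{equation}
Since $m=\Pi^0_t*u$, Jensen's inequality gives $\int\sigma(m)dV\le\int\sigma(u)dV$. It also allows us to replace $u_T$ by $m_T$ in the last term of \eqref{pot}, for a lower bound.

{\it Step 2: the determinant.} The kernel $a_TS$ is the integral against $dV$ of the kernels
$$K_{t,x}(y,y')=2\pi e^{-2t}P_t(x-y)P_t(x-y')\,(\bar y-\bar y').$$
Writing $y-y'=(y-x)-(y'-x)$ shows that $K_{t,x}$ has rank at most two, and trace norm $O(m_t(x))$ on $L^2(M)$. Let $L=\int_{\{m>\delta\}}K_{t,x}\,dV$. Then $\|L\|_1\lesssim\delta^{-1}\int\sigma(m)dV$. The function $\ln(1+x^2)$ is $1$-Lipschitz and at most $x^2$, so Mirsky's inequality gives
$$\ln\det(1+K_T^*K_T)\le\|K_T-L\|_2^2+\|L\|_1 .$$
The kernel of $L$ is $a'S$, where $0\le a'\le a_T$. Consequently
$$(\sqrt{a_T}-a')^2\le\sqrt{a_T}(\sqrt{a_T}-a')\le(a_T-a')+a'(1-a_T),$$
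and
$$\frac12\|K_T-L\|_2^2\le\pi\int_{\{m\le\delta\}}u^2dV+\pi\int_{\{m>\delta\}}r\,dV,$$
where
$$r=r_t(x)=4\pi e^{-2t-2T}\int\Big(\int P_t(x-y)P_T(x'-y)M(dy)\Big)^2dx' .$$
For $t\le T$ we have $P_t(x-y)\lesssim e^{2t}|e^t(x-x')|_*^{-3}|e^T(x'-y)|_*^3$, whence $r_t\lesssim\Pi^0_t*(m_T^2)$. We also have $m_T^2\le\delta^2+2(m_T^2-\Psi(m_T))$. So
$$\int_{\{m>\delta\}}r\,dV\lesssim\int\sigma(m)dV+e^{2T}\!\int\big(m_T^2-\Psi(m_T)\big)dx .$$
The last term is absorbed by $\pi/\beta^2$ times the last term of \eqref{pot}.

Since $u\le C_0m$, we have $\Psi''(u)\ge2\Theta(m)$, and hence $\Psi''(u)\ge2W+\frac\omega4\Psi''(u)$. Also $(1_{m\le\delta}-W)u^2\lesssim\fd$. Altogether,
\begin{equation}\label{pre}
F_T\le\pi\int W\eta\,dV-\frac\pi{\beta^2}\int\Big(\sigma(u)+\frac\omega4\Psi''(u)|\nabla u|^2\Big)dV+C\int\big(\delta^{-1}\sigma(m)+\fd\big)dV
\end{equation}
with an absolute constant $C$.

{\it Step 3: a Hardy inequality.} We claim that
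\begin{equation}\label{hardy}
\int\omega\,\tau(m)^2dV\lesssim\int\big(\sigma(u)+\omega\Psi''(u)|\nabla u|^2\big)dV+C_* .
\end{equation}
When $\beta^2/\delta$ is small, \eqref{pre} and \eqref{hardy} prove the lemma.

In this step write $\tau=\tau(u)$. We have $0\le2\tau^2-u(\tau^2)'\le2\sigma$ and $|(\tau^2)''|+\tau'^2\lesssim\Psi''$. Moreover $\partial_t\omega_1=-(\omega_1-\omega_1^3)$ and $|\nabla\omega_1|\le\omega_1$. Integrate the derivative of $e^{2t}\int\omega_1\tau^2dx$ from $-\infty$ to $T$. The result is nonnegative, so
$$\int(\omega_1-\omega_1^3)\tau^2dV\lesssim\int\omega_1\big(\sigma(u)+\Psi''|\nabla u|^2+\tau|\nabla\tau|\big)dV .$$
In the variable $\hat x=e^tx$ we have $\nabla\cdot(\hat x\,\omega_1^2)=2\omega_1^4$. Hence
$$\int\omega_1^4\tau^2dV\le\int\omega_1\tau|\nabla\tau|\,dV .$$
Add the two inequalities and use $\omega_1-\omega_1^3+\omega_1^4\ge\omega_1/2$. All the integrals are finite, so we may absorb the cross term by Cauchy--Schwarz. This gives
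$$\int\omega_1\tau^2dV\lesssim\int\omega_1\big(\sigma(u)+\Psi''|\nabla u|^2\big)dV .$$

The same argument applies to $\chi_0\omega_j$, with the extra term $\int\chi_0'\omega_j\tau^2dV$. The sum of the extra terms is at most $\int\sigma(u)dV+C_*$, by the last inequality of \eqref{Psi} with $\nu=\chi_0'\sum_j\omega_j$. Finally $\tau(m)^2\le\Psi(m)\le\Pi^0_t*\Psi(u)$ and $\Pi^0_t*\omega\lesssim\omega$. Since $\Psi=\tau^2+\sigma$, this proves \eqref{hardy}.\qed

\subsection{Proof of Lemma \ref{lem:main}}

From now on $\tau$ means $\tau(m)$.

{\it Step 1: switching on the scales.} Fix $t_0<T$, and for $t\in[t_0,T]$ let
$$\Phi_t=\int_{t_0\le t'\le t}\Big(2\pi W\eta-c_1\beta^{-2}\big(1-\tfrac12e^{-(t-t')/2}\big)\fd\Big)dV(t',x).$$
Then
\begin{equation}\label{Phidot}
\partial_t\Phi_t\le2\pi e^{2t}\!\int W\eta\,dx-\frac{c_1}{4\beta^2}\fD_t,
\end{equation}
where
$$\fD_t=e^{2t}\!\int\fd\,dx+\int_{t_0\le t'\le t}e^{-(t-t')/2}\fd\,dV .$$
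To avoid questions of integrability we replace the exponential by $\cE(x)=e^x/(1+e^x/L)$, which is bounded and satisfies $|\cE''|\le\cE'\le\cE$. The remaining integrands are controlled by $\int m^{3/2}dx$, which has finite moments of low order because $h\sim-2Q\ln|x|$ at infinity.

For a large constant $C_*$, let
$$\nu=C_*\big(1_{|t|\le T_0}\,\omega_1+1_{t\ge T_0}\,e^{-t}|x|_*^{-1}\big).$$
The integral of $\nu^3\,dV$ over all $(t,x)$ is finite. We shall prove that
\begin{equation}\label{key}
\E_{c_0}\Big[\cE'(\Phi_t)\,e^{2t}\!\int W\eta\,dx\Big]\lesssim\E_{c_0}\Big[\cE'(\Phi_t)\Big((1+\delta^2\beta^{-2})\fD_t+C_*e^{2t}\!\int\nu^3dx\Big)\Big].
\end{equation}
For $\delta$ and then $\beta$ small, \eqref{Phidot}, \eqref{key} and Gr\"onwall's lemma give $\E_{c_0}[\cE(\Phi_T)]\le C_*$. The lemma follows on letting $L\to\infty$ and then $t_0\to-\infty$, by Fatou's lemma.

To prove \eqref{key}, we dilate the plane so that $t=0$. We write $P,\Pi,\Phi,\fD$ for the objects at this scale.

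{\it Step 2: cutoffs.} Let $\xi$ be a smooth function with values in $[0,1]$ and with derivatives $O(1)$. We take it equal to $0$ within distance $1$ of the insertions, and equal to $1$ at distance more than $3$ from them. Put $w=\omega+\nu$. Then $w(y)\lesssim|x-y|_*w(x)$ and
\begin{equation}\label{wbound}
(1-\xi)+|\nabla\xi|+|\nabla^2\xi|+1_{\operatorname{supp}\xi}\big(\beta|\nabla h|+\beta|\nabla^2h|+|\nabla G*\varrho|\big)\lesssim w .
\end{equation}
At original scales $t\ge T_0$, this follows from $\beta|\alpha_j|\le2$. At scales $t\le-T_0$, it follows from $h=-2Q\ln|x|+O(1/|x|)$, once $T_0$ is large. In between, it follows from the choice of $\nu$.

Choose smooth functions $\vartheta_l$, $l\ge0$, with $\sum_l\vartheta_l^2=1$ on $(0,\delta]$ and $|u\vartheta_l'(u)|\lesssim1$, such that $\vartheta_l$ is supported in $[4^{-l-1}\delta,4^{-l+1}\delta]$. We fix $x$ and $l$, and set
$$\Lambda=W\vartheta_l(u)^2,\qquad r=2^l,\qquad e=w(x)+m/\delta .$$
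Let $1_l$ be the indicator of the event that $m\le\delta$ and $u\in\operatorname{supp}\vartheta_l$. On this event $r^{-2}\asymp u/\delta\lesssim e$.

{\it Step 3: a test vector.} Let $G_r=G*P_{-\ln r}$. It satisfies $|\nabla G_r(z)|\lesssim|z|/r^2$ and $|\nabla^2G_r|\lesssim r^{-2}$. Put
$$p(y)=P(x-y)\xi(y),\qquad u^\xi=\int p\,dM,\qquad g=\nabla(P_{-\ln r}*X)(x),$$
and define
$$Y=\int\big(-\nabla p-\beta p\nabla h+\beta^2p\,\nabla G_r(x-\cdot)\big)dM-\beta u^\xi g .$$
Formally $Y$ is $\beta\int p\,(\nabla X-g)\,dM$, corrected by the contraction of $g$ with $M$. Section \ref{sec:gff} therefore gives
\begin{equation}\label{IBP}
\E_{c_0}[Y_iH]=\beta\,\E_{c_0}[\cD_iH]+\E_{c_0}[B_iH],\qquad i=1,2,
\end{equation}
where $\cD_i$ is the derivative with respect to $\phi$ in the direction
$$y'\mapsto\int p(y)\big(\partial_iG(y-y')-\partial_iG_r(x-y')\big)M(dy).$$
The term $B$ comes from the constant mode. It is $\beta\int p(y)\big(\nabla G*\varrho(y)-\nabla G_r*\varrho(x)\big)M(dy)$ times the logarithmic derivative of the density of $c$, which is $O(\beta)$. By \eqref{wbound}, $|B|\lesssim\beta^2em$.

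Let $U=\nabla u-Y$. Then
$$U=\int k\,dM+\beta u^\xi g,\qquad\text{with}\quad|k|+|\nabla k|\lesssim e\,\Pi(x-\cdot).$$
The vector $U$ contains the part of the gradient which comes from much coarser scales. We have no bound on it, but it appears with the favourable sign in the identity
\begin{equation}\label{CR}
\eta=u^2-2\beta^{-2}\,Y\cdot(\nabla u+U)-2\beta^{-2}|U|^2 .
\end{equation}

{\it Step 4: integration by parts.} Suppose that $|f_i|+|\nabla f_i|\le\Pi(x-\cdot)$ for $i=1,2$. Since $\nabla G$ is odd, we may symmetrize near the diagonal, and we get
\begin{equation}\label{sym}
\Big|\iint f_1(y)f_2(y')\nabla G(y-y')M(dy)M(dy')\Big|\lesssim m^2 .
\end{equation}
We now compute the action of $\cD$ on the factors of $H=\cE'(\Phi)\Lambda(\nabla u+U)$.

First, $\nabla P(x-y')=(y'-x)P(x-y')$, and the symmetrization of $(y'-x)\cdot\nabla G(y-y')$ in $(y,y')$ equals $\frac12$. Using \eqref{wbound} and \eqref{sym} for the corrections, we find
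\begin{equation}\label{D1}
\sum_i\cD_i\partial_iu=\frac\beta2u^2+O(\beta em^2).
\end{equation}

Second, $\iint p(y)p(y')\nabla G(y-y')=0$ by oddness, so $|\cD u^\xi|\lesssim\beta u^\xi m/r^2$. We also have $|\cD g|\lesssim m/r^2$ and $|\beta u^\xi g|\lesssim|U|+em$. Together with \eqref{sym}, this gives
\begin{equation}\label{D2}
|\cD U|\lesssim\beta(e+e^2)m^2+\beta em|U| .
\end{equation}

Third, $|\xi(y)-\xi(y')|\lesssim|y-y'|(w(y)+w(y'))$, so the same symmetrization gives $|\cD u|\lesssim\beta em\,u$. By \eqref{sym}, $|\cD m|\lesssim\beta m^2$. Since $|\Theta'|\lesssim\Theta^{1/2}/\delta$, we obtain
\begin{equation}\label{D3}
|\cD\Lambda|\lesssim\beta em\,\Lambda^{1/2}.
\end{equation}

Multiply \eqref{CR} by $\cE'(\Phi)\Lambda$ and apply \eqref{IBP}. The main term of \eqref{D1} cancels $u^2$ exactly. Thus $\E_{c_0}[\cE'(\Phi)\Lambda\eta]$ is at most the expectation of $\cE'(\Phi)1_l$ times
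$$-2\beta^{-2}\Lambda|U|^2+C\Big((e+e^2)m^2+em\Lambda^{1/2}|U|+\beta^{-1}\Lambda(m+|U|)|\cD\Phi|\Big).$$
Completing the square in $U$, we arrive at
$$\E_{c_0}[\cE'(\Phi)\Lambda\eta]\lesssim\E_{c_0}\Big[\cE'(\Phi)\,1_l\Big((e+e^2)m^2+\beta^{-1}m|\cD\Phi|+|\cD\Phi|^2\Big)\Big].$$
We sum over $l$ and integrate over $x$. At each $x$ at most three values of $l$ contribute. By \eqref{Psi}, the first term gives $O(\fD)+C_*\int\nu^3dx$. The other two are handled by the following lemma, which completes the proof of \eqref{key}.\qed

\begin{lemma}\label{lem:force}
Almost surely,
$$\sum_l\int1_l\big(\beta^{-1}m|\cD\Phi|+|\cD\Phi|^2\big)dx\lesssim\delta^2\beta^{-2}\fD .$$
\end{lemma}

\subsection{Proof of Lemma \ref{lem:force}}

Let $\gamma=\beta^2\,\delta\Phi/\delta M$. It is here that we use the fact that $\Phi$ only involves scales coarser than the current one. With $\lambda(m)=\tau(m)^2/m$, the definition of $\Phi$ gives
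$$|\gamma|+|\nabla\gamma|\lesssim\gamma^*:=\int e^{-j}\,\Pi_{-j}*\lambda(m_{-j})\,dj ,$$
where $j\ge0$ runs over the scales present in $\Phi$. We have $\lambda\le\tau\le\delta$, so $\gamma^*\le\delta$. Also $\gamma^*(y)\asymp\gamma^*(y')$ for $|y-y'|\le1$. Define
$$\rho=\gamma M,\qquad\rho^*=\gamma^*M,\qquad E=\{x:m(x)\le\delta\},\qquad\cM\rho^*(x)=\sup_{d\ge1}d^{-2}\rho^*(B(x,d)).$$

{\it Step 1: a pointwise bound.} We have $\cD\Phi=\beta^{-1}J$, where
$$J=\iint p(y)\big(\nabla G(y-y')-\nabla G_r(x-y')\big)M(dy)\rho(dy').$$
We split the kernel into three parts.

The part $\nabla(G-G_1)(y-y')$ is odd and has Gaussian decay. Symmetrizing as in \eqref{sym}, we see that it contributes $O(m\,\cM\rho^*(x))$.

The part $\nabla G_1(y-y')-\nabla G_1(x-y')$ equals
$$(y-x)\cdot\nabla^2G_1(x-y')+O\big(|x-y|_*^5|x-y'|_*^{-3}\big).$$
It contributes $O(m\,\mathcal N(x))$, where $\mathcal N=|\nabla^2G_1*\rho|+\cM\rho^*$.

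The part $\nabla(G_1-G_r)(x-y')$ has a radially decreasing majorant which is bounded and has integral $O(r)$. It contributes $O(ur\,\cM\rho^*(x))$.

When $1_l=1$ we have $m+ur\lesssim(\delta m)^{1/2}$. Hence
$$m|J|+|J|^2\lesssim\delta^{1/2}m^{3/2}\mathcal N+\delta^2\mathcal N^2 .$$
Since $\int_Em^3dx\lesssim\delta\fD$, Cauchy--Schwarz reduces the lemma to
\begin{equation}\label{NL2}
\int_E\mathcal N^2dx\lesssim\delta^2\fD .
\end{equation}

{\it Step 2: the mass of balls centred on $E$.} We claim that
\begin{equation}\label{carleson}
\rho^*(B(x,d))\lesssim\delta^2d^2\qquad\text{for }x\in E,\ d\ge1 .
\end{equation}
Let $m'_{-j}\le m_{-j}$ be the function built from the restriction of $M$ to this ball. Since $\lambda\le\delta$ and $m\lambda(m)\le\delta^2$,
$$\rho^*(B(x,d))=\int dj\;e^{-2j}\!\int\lambda(m_{-j})\,m'_{-j}\,dx'\le\delta\int dj\;e^{-2j}\!\int\min(\delta,m'_{-j})\,dx' .$$
The ball has mass $O(\delta d^6)$, because $m(x)\le\delta$. Therefore
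$$m'_{-j}(x')\lesssim\delta d^6e^{-j}\big(1+e^{-j}\operatorname{dist}(x',B(x,d))\big)^{-6}.$$
It follows that $e^{-2j}\int\min(\delta,m'_{-j})dx'\lesssim\delta d^2(e^{-2j}+e^{-j/3})$. Integrating over $j$ gives \eqref{carleson}.

{\it Step 3: a Whitney decomposition.} We argue as in the Calder\'on--Zygmund theory \cite{St}. Partition the plane into dyadic squares $\Omega$ of side $d_\Omega\ge1$, with $d_\Omega\asymp1+\operatorname{dist}(\Omega,E)$, such that the squares with $d_\Omega>1$ do not meet $E$. Let $\bar\rho$ and $n$ be the functions obtained by averaging $\rho$ and $\rho^*$ over each square.

On $E$, the function $\cM\rho^*$ is bounded by a constant times the Hardy--Littlewood maximal function of $n$. Convolution with $\nabla^2G_1$ is a bounded Fourier multiplier, so $\|\nabla^2G_1*\bar\rho\|_2\lesssim\|n\|_2$. Finally, for $x\in E$,
$$|\nabla^2G_1*(\rho-\bar\rho)(x)|\lesssim\sum_\Omega\frac{d_\Omega\,\rho^*(\Omega)}{(d_\Omega+\operatorname{dist}(x,\Omega))^3}.$$
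The integral of the right-hand side against a function $v\ge0$ is bounded by a constant times the integral of $n$ against the maximal function of $v$. By duality and the maximal inequality, $\int_E\mathcal N^2\lesssim\|n\|_2^2$.

On a square with $d_\Omega>1$, we have $n\lesssim\delta^2$ by \eqref{carleson}, and $\tau\ge\delta/2$. So $n^2\lesssim\delta\tau^3$ there. On a unit square, $m\asymp\tau$ by \eqref{basic}. So $n\lesssim\tau\gamma^*$ and $n^2\lesssim\delta\tau^2\gamma^*$ there. By Young's inequality,
$$e^{-j}\tau^2\;\Pi_{-j}*\tau(m_{-j})\le e^{-j/4}\tau^3+e^{-5j/2}\big(\Pi_{-j}*\tau(m_{-j})\big)^3 .$$
We integrate over $x$ and $j$ and use Jensen's inequality. Since $dV=e^{-2j}dj\,dx$, this yields $\int\tau^2\gamma^*dx\lesssim\delta\fD$. Hence $\|n\|_2^2\lesssim\delta^2\fD$, which proves \eqref{NL2}.\qed

\section{Perspectives and conjectures}

\subsection{The structure constants}

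By Theorems \ref{th:seiberg} and \ref{th:mobius}, the three point function is determined by a positive constant $C_\beta(\alpha_1,\alpha_2,\alpha_3)$. The formula of \cite{RS,Pog} thus becomes a statement about a well defined quantity.

\begin{conjecture}
Up to the normalization of $\mu$ and an overall factor, $C_\beta$ is given by the formula of \cite{RS,Pog}.
\end{conjecture}

A proof along the lines of \cite{KRV1,KRV2} would require the local version of Theorem \ref{th:susy}, that is, the holomorphy of the supercurrent. It would also require the degenerate fields, the simplest of which lies in the Ramond sector. We have treated neither here.

\subsection{Larger couplings}

The physical range is $\beta\le\sqrt2$. Our proof of stability needs the factor $\beta^{-2}$ in \eqref{pre} to be large. There is a natural threshold at $Q=2$, that is $\beta=2-\sqrt2$. Beyond it, the free field has points at which $m_t$ is unbounded as $t\to\infty$.

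\begin{conjecture}
Theorems \ref{th:seiberg} and \ref{th:mobius} hold for all $\beta<2-\sqrt2$. For $2-\sqrt2<\beta<\sqrt2$, the correlation functions still converge under a suitable cutoff, but the law of $\phi$ is singular with respect to that of the free field.
\end{conjecture}

\appendix
\section{Estimates on the chaos}

In this appendix $c$ is fixed, and constants may depend on $\beta$, $\mu$ and the insertions. The constants $C,C_p$ which appear in exponents depend at most on $p$. Call {\it standard} the chaos $\hat M$, on a fixed ball, of a Gaussian field whose mean, and whose covariance minus $G$, are bounded in $C^1$. For fixed $p\ge1$ and small $\beta$, it satisfies \cite{RV1}
\begin{equation}\label{mom}
\E\big[\hat M(B(y,\lambda))^p\big]\lesssim\lambda^{2p-p(p-1)\beta^2/2}.
\end{equation}

Let $B_k$ be a ball of radius $\rho_k$ at distance at least $9\rho_k$ from the insertions, and let $\phi_k$ be the average of $\phi$ against a bump function on $B_k$. On $3B_k$, the measure $M$ is the image under an affine map of
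\begin{equation}\label{patch}
\rho_kA_k\hat M_k,\qquad A_k=\rho_k^{\beta Q}e^{\beta\phi_k},
\end{equation}
where $\hat M_k$ is standard, uniformly in $k$.

\begin{lemma}\label{lem:A2}
Let $|k(y)|\lesssim|y|^{-1}e^{-|y|^2/8}$ and $\int k(y)|y|^{-\beta^2}dy=0$. Let $\hat M$ be standard, and let $f$ be Lipschitz with compact support. Then, for $\lambda\le1$,
$$\E\Big|\iint f(y,y')\,\lambda^{-2}k\Big(\frac{y-y'}\lambda\Big)\hat M(dy)\hat M(dy')\Big|^2\lesssim\lambda^{1/2}.$$
\end{lemma}

\pf The second moment is an integral over $y_1,\dots,y_4$. The integrand is the product of the two kernels, of $\prod_{i<j}|y_i-y_j|^{-\beta^2}$ and of a Lipschitz function. The region $|y_1-y_3|\le\lambda^{1/2}$ contributes $O(\lambda^{1-6\beta^2})$.

Outside this region we may assume that $|y_1-y_2|$ and $|y_3-y_4|$ are less than $\lambda^{1/2}/10$, up to an error smaller than any power of $\lambda$. Replace $y_2$ by $y_1$ in all the factors except $|y_1-y_2|^{-\beta^2}$ and the first kernel. The integral over $y_2$ then vanishes, up to the same kind of error. The replacement costs
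$$O\Big(\lambda^{1-2\beta^2}\iint|y_1-y_3|^{-1-4\beta^2}dy_1\,dy_3\Big)=O(\lambda^{1-2\beta^2}).$$
\qed

\begin{lemma}\label{lem:A1}
Let $\alpha_j<Q$, and let $\mathcal Z$ be a finite set containing the insertions. Call a smooth function $f$ on $\C\setminus\mathcal Z$ admissible if $|f|\le1$ and $|\nabla f|\lesssim1/\operatorname{dist}(\cdot,\mathcal Z)$. There are $\theta,\kappa>0$ such that
$$\E\Big(e^{2t}\!\int m_t^4dx\Big)^\theta+\E\Big(\int_t^{t+1}|N_{t'}[fM]|\,dt'\Big)^\theta\lesssim e^{-\kappa|t|}$$
for all $t\in\R$, uniformly in admissible $f$. For $t\le0$, the same bound holds for $e^{2t}\int m_t^2dx$.
\end{lemma}

\pf Cover $\C\setminus\mathcal Z$ by balls $B_k$ as above, with $\rho_k$ comparable to the distance to $\mathcal Z$, and with boundedly many balls of each dyadic size. Let $(f_k)$ be an adapted partition of unity.

The variable $\phi_k$ is Gaussian with variance $|\ln\rho_k|+O(1)$. Its mean is $-\alpha\ln\rho_k+O(1)$ near a point of weight $\alpha$, where the extra points of $\mathcal Z$ have weight $0$. Near infinity the mean is $-2Q\ln\rho_k+O(1)$. So for small $\theta$,
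$$\E A_k^\theta\lesssim\rho_k^{\theta\beta(Q-\alpha)/2}\ \text{ near a point of weight }\alpha,\qquad\E A_k^\theta\lesssim\rho_k^{-\theta/2}\ \text{ near infinity.}$$
Small powers are subadditive, and Cauchy--Schwarz separates $A_k$ from $\hat M_k$. We can therefore estimate the balls one at a time. Put $\lambda_k=e^{-t}/\rho_k$.

Up to a constant, $e^{2t}\int m_t^pdx$ is at most the sum of $(e^tM(\square))^p$ over the squares of a grid of mesh $e^{-t}$. By \eqref{patch} and \eqref{mom}, a ball with $\lambda_k\le1$ contributes $A_k^p$ times a variable of mean $O(\lambda_k^{p-2-p(p-1)\beta^2/2})$. The other balls meet boundedly many squares, and they add $\lambda_k^{-1}A_k\hat M_k(\C)$ to $e^tM(\square)$. Summing over $k$ gives the claims for $p=4$ and $p=2$.

In $N_t[fM]$, insert $\sum_kf_k(y)$. The balls with $\lambda_k>1$ contribute $O(\sup m_t^2)$ in total. For $\lambda_k\le1$, the part where $y'$ lies outside $2B_k$ is $O(\lambda_k^8\sup m_t^2)$, by the Gaussian decay of $k_t$. By \eqref{basic}, $\sup m_t^4\lesssim e^{2t}\int m_t^4dx$, which has just been bounded. After a smooth cutoff in $y'$, the remaining part is $A_k^2$ times a variable of $L^2$ norm $O(\lambda_k^{1/4})$, by \eqref{mean0} and Lemma \ref{lem:A2}. Summing over $k$ concludes the proof.\qed

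\begin{lemma}\label{lem:A3}
Let $|\alpha_j|\le3Q/4$, fix $p\ge1$, and let $\beta$ be small depending on $p$. Then the variable $A$ of Theorem \ref{th:susy} is in $L^p$. If $k^T(y)=e^{2T}k(e^Ty)$, where $|k(y)|\lesssim|y|^{-1}e^{-|y|^2/8}$, then for $T\ge0$
$$\Big\|\iint|k^T(y-y')|M(dy)M(dy')\Big\|_p\lesssim e^{C_p\beta^2T}.$$
If moreover $\int k(y)|y|^{-\beta^2}dy=0$, and $(f_i)$ is a smooth partition of unity at scale $e^{-T/2}$, then $\sum_i|\iint f_i(y')k^T(y-y')M(dy)M(dy')|$ tends to $0$ in $L^p$.
\end{lemma}

\pf Let $\varpi$ be a positive function, continuous off the insertions, which equals $|y-z_j|^{-0.77}$ near $z_j$ and $|y|^{-7/4}$ near infinity. It is square integrable. Since $\beta\alpha_j\le\frac34+O(\beta^2)$, it follows from \eqref{mom} and \eqref{patch} that, for $\rho\le1$,
\begin{equation}\label{momB}
\|M(B(y,\rho))\|_p\lesssim\rho^{-C_p\beta^2}\int_{B(y,\rho)}\varpi .
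\end{equation}
A union bound over dyadic squares, with a large exponent, gives the moments of $A$.

For the second claim, decompose $|y-y'|$ dyadically and apply Minkowski's inequality and \eqref{momB}. We obtain the bound $e^{C_p\beta^2T}\int\varpi^2$. If $y'$ is restricted to a region, the integral of $\varpi^2$ may be restricted to an $e^{-T/2}$-neighbourhood of that region, up to a negligible error.

For the last claim, the indices $i$ within distance $O(e^{-T/2})$ of an insertion thus contribute $O(e^{-T/5})$ in $L^1$. For the others, we use \eqref{patch} at scale $e^{-T/2}$, and Lemma \ref{lem:A2} with $\lambda=e^{-T/2}$. Their sum has $L^1$ norm $O(e^{-T/8+C\beta^2T})$. We conclude by interpolation with the second claim, applied with exponent $2p$.\qed

\end{document}
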